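# Score matching and adaptive regression in high dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Can regression coefficients be estimated as accurately when the error distribution is unknown as when it is known? With a fixed number of covariates, the classical answer is yes. When the number of covariates $p$ is proportional to the sample size $n$, the optimal loss of Bean, Bickel, El Karoui and Yu takes the error distribution as an input, and to our knowledge the question has remained open. We answer it for Gaussian designs. Leave-one-out residuals behave like the errors observed in Gaussian noise, so they can be denoised by minimizing Stein's unbiased risk estimate, equivalently by score matching. Iterating this step gives a polynomial-time estimator that attains the known-distribution benchmark for every error law with finite variance. For log-concave errors with finite Fisher information, no estimator does better, even one that is given the error law. The guarantee is uniform over error laws of bounded second moment as soon as $p\ge n^{1/2+\gamma}$, and we show that such uniformity is impossible when $p=o(\sqrt n)$.

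## 1 Introduction

Adaptive estimation asks whether a statistician who does not know the error distribution can match one who does (Stein, 1956; Stone, 1975; Bickel, 1982). We study this question in the linear model

$$
y=X\beta+\varepsilon,\qquad x_i\overset{\text{iid}}{\sim}\mathrm N(0,\Sigma),\qquad \varepsilon_i\overset{\text{iid}}{\sim}F,\qquad i=1,\dots,n. \tag{1}
$$

The $x_i\in\mathbb R^p$ are the rows of $X$ and are independent of $\varepsilon$. All of $\beta$, $\Sigma\succ0$ and $F$ are unknown. The loss is $\|\hat\beta-\beta\|_\Sigma^2=(\hat\beta-\beta)^\top\Sigma(\hat\beta-\beta)$.

When $p/n\to\kappa\in(0,1)$, the Fisher information of $F$ no longer determines the attainable accuracy. Let $\mathcal I(v)$ be the Fisher information of $F*\mathrm N(0,v)$, and define

$$
v_*(\kappa)=v_*(\kappa;F):=\sup\{v>0:\ v\,\mathcal I(v)\le\kappa\},\qquad \sup\emptyset:=0. \tag{2}
$$

For log-concave $F$, Bean et al. (2013) identified $v_*(\kappa)$ as the smallest limiting squared error of a convex M-estimator. The loss that attains it is built from $F$ and is in general not the negative log-likelihood. Our question is whether $v_*$ can be attained without knowing $F$.

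The classical recipe estimates the score of $F$ from residuals. It breaks down here, because a residual differs from the corresponding error by an amount that does not vanish. For leave-one-out residuals, however, the difference is approximately Gaussian. Recovering the errors from them is therefore an empirical Bayes problem with prior $F$.

We solve that problem with the idea of Ghosh, Ignatiadis, Koehler and Lee (2025). They fit a nonparametric denoiser by minimizing Stein's unbiased risk estimate (SURE), which is Hyvärinen's score matching objective. They control the derivative of the score by the score itself, using the analytic structure of Gaussian mixtures. Our contributions are as follows.

- We construct an estimator that alternates a least squares projection with a score matching step (Section 2). It attains $v_*$ for every $F$ with finite variance (Theorem 1 and Corollary 2). We assume no density, symmetry or shape constraint.
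- The guarantee holds uniformly in $F$, and over the whole range $n^{1/2+\gamma}\le p\le(1-\gamma)n$.
- For log-concave $F$ with finite Fisher information, and more generally when the root in (2) is always unique, $v_*$ is a lower bound for all estimators, including those that know $F$ (Theorem 3). The estimator is thus adaptive in the classical sense.
- The exponent $1/2$ is sharp. If $p=o(\sqrt n)$, no estimator attains $v_*$ uniformly (Theorem 4). Uniform adaptation is therefore easier with many covariates than with few.

### 1.1 Related work

**Connection to adaptive and robust regression.** Spline score matching goes back to Cox (1985), and Jin (1992) used it for adaptive estimation. Feng, Kao, Xu and Samworth (2024) use score matching to learn the best convex loss. These results concern fixed $p$. For a symmetric location model, Gupta, Lee and Price (2023) give finite-sample guarantees in terms of a smoothed Fisher information.

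In the proportional regime, El Karoui et al. (2013), Donoho and Montanari (2016) and El Karoui (2018) characterize the risk of a given M-estimator. Bellec and Koriyama (2025) estimate this risk from the data and tune the scale of a given loss. That yields the best member of the family, which need not attain (2).

**Connection to message passing.** Our iteration has the form of orthogonal or vector approximate message passing (Ma and Ping, 2017; Rangan, Schniter and Fletcher, 2019; Takeuchi, 2020). Learning the denoiser along the way is not a new idea. Guo and Davies (2015) and Xue, Ma and Yuan (2017) tune denoisers by SURE. Kamilov et al. (2014) and Fletcher et al. (2017) prove consistency for parametric families. Zhong, Su and Fan (2022) use nonparametric maximum likelihood in principal component analysis.

Our analysis uses the conditioning technique of Bolthausen (2014) and Bayati and Montanari (2011), with an explicit remainder as in Li and Wei (2022). What we add is a bound that is uniform over a nonparametric class and remains sharp as $p/n\to0$.

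**Connection to empirical Bayes.** Lemma 5 below is a local version of the interpolation inequality of Ghosh et al. (2025), who treat compactly supported priors. To remove the support condition we use a posterior moment bound from Jiang and Zhang (2009). Chen and Wu (2026) use related polynomial approximation arguments for regret bounds. Fan, Shen, Wang and Wu (2026) study the complementary regression problem in which the unknown distribution is that of the coefficients.

## 2 The general setting

Write $\sigma^2=\int x^2\,dF$, $\kappa=p/n$ and $\lambda^2=\kappa/(1-\kappa)$. We do not require $F$ to be centered. For $x\in\mathbb R^n$, let $\langle x\rangle$ be the average of its entries and $\|x\|_n^2=\langle x^2\rangle$. Functions act on vectors entrywise, and $|\cdot|$ is the Euclidean norm.

### 2.1 The benchmark

Let $f_v$ be the density of $F*\mathrm N(0,v)$ and $s_v=f_v'/f_v$ its score, so that $\mathcal I(v)=\int s_v^2f_v$. The function $\mathcal I$ is continuous and nonincreasing, and

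$$
(\sigma^2+v)^{-1}\le\mathcal I(v)\le v^{-1}.
$$

Its limit $\mathcal I(0)$ at zero is the Fisher information of $F$. By Stam's (1959) inequality,

$$
\mathcal R(v):=1/\mathcal I(v)-v\in[0,\sigma^2]\quad\text{is nondecreasing.} \tag{3}
$$

The condition $v\mathcal I(v)\le\kappa$ is equivalent to $v\le\lambda^2\mathcal R(v)$. In particular $v_*\le\lambda^2\sigma^2$, which is the limiting error of least squares.

If $F$ has a log-concave density, then $v\mathcal I(v)$ is strictly increasing, so the root in (2) is unique. Indeed, $s_v'\le0$ by log-concavity, and $1+vs_v'>0$ because it is a rescaled posterior variance. Since $\mathcal I'=-\int(s_v')^2f_v$ and $\mathcal I=-\int s_v'f_v$,

$$
(v\mathcal I)'=\int(-s_v')(1+vs_v')f_v>0 .
$$

### 2.2 SURE, score matching and divergence-free denoisers

Suppose that we observe $e=\varepsilon+\sqrt vZ$ with $Z$ standard Gaussian. For the denoiser $e-\psi(e)$, SURE (Stein, 1981) equals

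$$
v+\langle\psi(e)^2\rangle-2v\langle\psi'(e)\rangle .
$$

We impose $\langle\psi'(e)\rangle=1$. This makes the denoiser divergence-free, so that its error is nearly uncorrelated with $Z$. Under the constraint, SURE is $\|\psi(e)\|_n^2-v$, and it can be minimized without knowing $v$.

This is the same as score matching (Hyvärinen, 2005). The score matching objective of $-c\psi$, minimized over $c$, is $-\langle\psi'\rangle^2/\langle\psi^2\rangle$. In the population, the minimizer is $\psi=-s_v/\mathcal I(v)$ and the minimal risk is $\mathcal R(v)$.

### 2.3 The estimator

Put $\ell=\log n$ and

$$
\Lambda=e^{\ell^{1/4}},\quad T=\lceil\ell^{2/3}\rceil,\quad \rho=\lambda/\ell,\quad h=\lambda/\Lambda,\quad m=\lceil\Lambda^2/\lambda^2\rceil .
$$

Let $B$ be the cubic B-spline supported on $[-2,2]$, and let $\bar B(z)=\min\{1,(3-|z|)_+\}$. Set $B_k(z)=B(z/h-k)$ and $\bar B_k(z)=\bar B(z/h-k)$. For $\theta\in\mathbb R^{2m+1}$, define a spline and its envelope by

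$$
\psi_\theta=\sum_{|k|\le m}\theta_kB_k,\qquad M_\theta^2=\sum_{|k|\le m}\theta_k^2\bar B_k^2 .
$$

Given $e\in\mathbb R^n$, let $\hat\theta$ be the minimum-norm solution of the convex program

$$
\min_\theta\ \|\psi_\theta(e)\|_n^2\quad\text{subject to}\quad \langle\psi_\theta'(e)\rangle=1,\quad \|\theta\|_\infty\le\Lambda/\lambda,\quad \|M_\theta(e)\|_n\le\Lambda. \tag{4}
$$

Set $\mathsf D(e)=e-\psi_{\hat\theta}(e)$, or $\mathsf D(e)=0$ if (4) is infeasible.

Let $P$ be the orthogonal projection onto the column space of $X$, and draw $\xi\sim\mathrm N(0,\mathrm{Id}_n)$ independently of the data. Starting from $g_0=0$, compute for $t=1,\dots,T$

$$
e_t=g_{t-1}+\frac{(\mathrm{Id}-P)(y-g_{t-1})}{1-\kappa}+\rho\,\xi,\qquad g_t=\mathsf D(e_t). \tag{5}
$$

The estimator is

$$
\hat\beta=(X^\top X)^{-1}X^\top(y-g_T). \tag{6}
$$

Here $g_t$ estimates $\varepsilon$, and $e_t$ plays the role of the vector of leave-one-out residuals. The procedure uses neither $F$ nor $\Sigma$. The distribution of its loss does not depend on $\beta$ or $\Sigma$.

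## 3 Statistical guarantees

The main ideas of the proofs are in Section 4, and the complete arguments are in the supplement.

### 3.1 Uniform adaptation

**Theorem 1.** For every $\gamma\in(0,1/2)$ there is $n_0(\gamma)$ with the following property. Suppose that $n\ge n_0(\gamma)$, that $n^{1/2+\gamma}\le p\le(1-\gamma)n$, and that $\int x^2\,dF\le\log n$. Then, with probability at least $1-2/\log n$,

$$
\|\hat\beta-\beta\|_\Sigma^2\le v_*\!\left(\Big(1+\frac1{\sqrt{\log n}}\Big)\frac pn\,;F\right)+\frac{p}{n\log n}.
$$

The distribution $F$ may depend on $n$ in any way. For fixed $F$ we obtain the following.

**Corollary 2.** Let $F$ have finite variance.

1. If $p/n\to\kappa\in(0,1)$, then $\|\hat\beta-\beta\|_\Sigma^2\le v_*(\kappa)+o_{\mathbb P}(1)$.
2. If $p/n\to0$ and $p\ge n^{1/2+\gamma}$, then $(n/p)\|\hat\beta-\beta\|_\Sigma^2\le1/\mathcal I(0)+o_{\mathbb P}(1)$.

Part 1 says that a single estimator matches the optimal M-estimator of Bean et al. (2013) for every log-concave $F$. Part 2 gives the Cramér–Rao constant for dimensions up to $o(n)$.

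### 3.2 Knowing the error distribution does not help

**Theorem 3.** Let $F$ have finite variance and finite Fisher information. Suppose that $v\mapsto v\mathcal I(v)$ is strictly increasing, as it is for log-concave $F$. Let $\Sigma=\mathrm{Id}$, $p/n\to\kappa\in(0,1)$ and $0<v_1<v_*(\kappa)$. Then no sequence of estimators $\tilde\beta$, even one depending on $F$, satisfies

$$
\inf_\beta\ \mathbb P_\beta\big(|\tilde\beta-\beta|^2\le v_1\big)\to1 .
$$

Lower bounds of this type also follow, under other conditions, from the Bayes risk formula of Barbier et al. (2019). We give a direct proof by the area argument of Méasson, Montanari and Urbanke (2008) and Deshpande and Montanari (2014).

### 3.3 The threshold $p\approx\sqrt n$

**Theorem 4.** Let $\Sigma=\mathrm{Id}$, $p\to\infty$ and $p/\sqrt n\to0$. For every sequence of estimators $\tilde\beta$ there are $\beta_n$ and $F_n$, with $\int x^2\,dF_n\le1$, such that

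$$
v_*(2p/n;F_n)=o(p/n)\qquad\text{and}\qquad\mathbb P\Big(|\tilde\beta-\beta_n|^2\ge\frac{p}{6n}\Big)\to1 .
$$

An estimator that is given $F_n$ can recover $\beta_n$ exactly, with probability tending to one.

A count explains the threshold. Residuals locate the errors to within about $\sqrt\kappa$. A fraction $\kappa$ of the errors is enough to determine $\beta$, and under a second moment bound that fraction can be spread over a range of length $\kappa^{-1/2}$. So $F$ has about $1/\kappa=n/p$ relevant features. Learning them is negligible compared with learning $\beta$ exactly when $n/p\ll p$.

**Scope.** Our results require a Gaussian design and finite variance. When $v\mathcal I(v)$ is not monotone, Theorem 1 still holds, but we do not claim that $v_*$ is optimal among all estimators. The tuning in Section 2.3 is chosen for the proof, and we have not studied it numerically.

## 4 Proof elements

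Assume the conditions of Theorem 1. Throughout the analysis, $n\ge n_0(\gamma)$ and $C$ denotes absolute constants. We write $A\lesssim A'$ or $A=\tilde O(A')$ when $|A|\le\Lambda^CA'$. The basic small parameter is

$$
\omega:=\sqrt n/p\le n^{-\gamma}.
$$

Call $v$ *admissible* if $\rho^2\le v\le2\lambda^2\ell^2$. For such $v$ we have $\mathcal I(v)\ge\ell^{-3}$.

### 4.1 Controlling the derivative of the score

To approximate $s_v$ by a spline we need a bound on $s_v'$. The standard bound is of order $1/v$. It is too weak when $\kappa\to0$, since $\mathcal I(v)$ can then be much smaller than $1/v$. We need to bound $s_v'$ in terms of $s_v$ itself. Put $R=\sqrt{20\ell}$ and $b=\rho/(100R)$.

**Lemma 5 (Local interpolation).** Let $v$ be admissible, and suppose that $f_v(z_0)\ge n^{-10}(2\pi v)^{-1/2}$. On $J=[z_0-2b,z_0+2b]$ we have $|s_v|\le1/b$, and

$$
\Big(\int_Jf_v\Big)\sup_J\big\{s_v^2+b^2(s_v')^2\big\}\le\ell^C\int_J(s_v^2+n^{-10})f_v .
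$$

### 4.2 One score matching step

The vectors $e_t$ are only approximately Gaussian perturbations of $\varepsilon$, and the direction of the perturbation depends on the data. The next result allows for both.

**Proposition 6.** Let $\Phi$ be an $n\times(T+2)$ standard Gaussian matrix independent of $\varepsilon$. With probability at least $1-n^{-2}$, the following holds simultaneously for all $a$, $\Delta$ and $\zeta\in[\omega,n^{-\gamma/2}]$. If

$$
e=\varepsilon+\Phi a+\Delta,\qquad v=|a|^2\text{ is admissible},\qquad\|\Delta\|_n\le\lambda^2\zeta,
$$

then $q=\mathsf D(e)-\varepsilon$ satisfies

$$
|n^{-1}\Phi^\top q|\lesssim\lambda\zeta,\qquad\|q\|_n^2\le\mathcal R(v)+\ell^{-2}.
$$

### 4.3 One projection step

Let $q_t=g_t-\varepsilon$ and $W=(P-\kappa\,\mathrm{Id})/(1-\kappa)$. Then (5) reads

$$
e_{t+1}=\varepsilon+Wq_t+\rho\xi .
$$

**Lemma 7.** One can construct a standard Gaussian matrix $\Phi=(\xi,\phi_0,\dots,\phi_T)$, independent of $\varepsilon$, such that the following holds with probability at least $1-n^{-2}$. Let $0\le t\le T$ and $\zeta\in[\omega,1]$. Suppose that $\|q_t\|_n\le\ell$ and, if $t\ge1$, that $|n^{-1}\Phi^\top q_t|\le\lambda\zeta$. Then $Wq_t+\rho\xi=\Phi a+\Delta$, where

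$$
\|\Delta\|_n\lesssim\lambda^2\zeta,\qquad|a|\ge\rho,\qquad|a|^2=\rho^2+\lambda^2\|q_t\|_n^2+\tilde O(\lambda^2\zeta).
$$

Moreover, $\|Pq_t\|_n^2\le\kappa\|q_t\|_n^2+\tilde O(\lambda^2\zeta)$.

Together, the two steps send the noise level $v$ to at most $\lambda^2\mathcal R(v)$, up to a small error. The largest fixed point of this map is $v_*$. The powers of $\lambda$ in the two statements match: the denoiser can amplify a perturbation by $1/\lambda$, and the projection returns only a fraction $\lambda$ of it in non-Gaussian directions. Each round therefore costs a factor $\Lambda^C$, and $\Lambda^{CT}=n^{o(1)}$.

---

# Supplement

## A Proofs for Section 4 and Theorem 1

We use the relations

$$
n^{-1/2}\le\lambda^2\le1/\gamma,\qquad n^{-1/2}\le\lambda^2\omega,\qquad p^{-1/2}\le\lambda\omega .
$$

Constants depending on $\gamma$ are absorbed into powers of $\ell$ by increasing $n_0(\gamma)$. The functions $B_k$, $k\in\mathbb Z$, are nonnegative and sum to one. At most four of them, and at most six of the $\bar B_k$, are nonzero at any point. Hence

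$$
|\psi_\theta^{(j)}|\le4h^{-j}M_\theta\ \ (j=0,1,2),\qquad\operatorname{Lip}(\psi_\theta),\ \operatorname{Lip}(M_\theta)\le4\|\theta\|_\infty/h . \tag{S1}
$$

### A.1 Proof of Lemma 5

Write $f=f_v$ and $s=s_v$. Let $\mathbb E_0$ denote expectation over $\varepsilon_1$ given $\varepsilon_1+\sqrt vZ=z_0$, and put $U=(\varepsilon_1-z_0)/\sqrt v$. Then, for complex $u$,

$$
\frac{f(z_0+\sqrt v\,u)}{f(z_0)}=e^{-u^2/2}\,\mathbb E_0e^{uU},\qquad\mathbb E_0e^{U^2/2}=\frac1{\sqrt{2\pi v}\,f(z_0)}\le e^{R^2/2}.
$$

Since $2|U|/R\le1+U^2/R^2$, Jensen's inequality gives $\mathbb E_0e^{2|U|/R}\le e^2$. For $|u|\le1/(10R)$, convexity then yields

$$
|\mathbb E_0e^{uU}-1|\le\tfrac12|u|R\,(e^2-1)<\tfrac13 .
$$

Thus $\log\{f(z)/f(z_0)\}$ is holomorphic and bounded by one on $|z-z_0|\le10b$. In particular $f/f(z_0)\in[e^{-1},e]$ on $J$. By Cauchy's estimate, $|s|\le1/(2b)$ on $|z-z_0|\le8b$.

Let $Q$ be the Taylor polynomial of $s$ at $z_0$ of degree $d=\lceil10\ell\rceil$. Then $|s-Q|\le2^{-d}/(2b)$ on $|z-z_0|\le4b$. By Cauchy's estimate again,

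$$
|s-Q|+b|s'-Q'|\le2^{-d}/b\le n^{-5}\quad\text{on }J .
$$

The Nikolskii and Markov inequalities for polynomials of degree $d$ state that

$$
\sup_J|Q|\le(d+1)\Big(\frac1{|J|}\int_JQ^2\Big)^{1/2},\qquad\sup_J|Q'|\le\frac{2d^2}{|J|}\sup_J|Q| .
$$

Therefore $\sup_J\{s^2+b^2(s')^2\}\le\ell^C|J|^{-1}\int_J(s^2+n^{-10})$. The claim follows because $f$ varies by at most a factor $e^2$ on $J$. ∎

### A.2 Spline approximation of the score

**Lemma S1.** For every admissible $v$ there is $\theta^v$ such that $\|\theta^v\|_\infty\le\ell^C/\lambda$, $\int M_{\theta^v}^2f_v\le\ell^C$, and

$$
\Big|\int\psi_{\theta^v}'f_v-1\Big|\le\frac{\ell^C}\Lambda,\qquad\int\psi_{\theta^v}^2f_v\le\frac1{\mathcal I(v)}+\frac{\ell^C}\Lambda .
$$

*Proof.* Drop $v$ from the notation. Partition $\mathbb R$ into cells of length $b$. Call a cell *heavy* if it contains a point $z_0$ as in Lemma 5, and attach to it one such interval $J$. This interval contains the $b$-neighborhood of the cell, and each point lies in at most five of these intervals. Summing Lemma 5 over heavy cells and using $\mathcal I\ge\ell^{-3}$ gives

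$$
\sum_J\Big(\int_Jf\Big)\sup_J\{s^2+b^2(s')^2\}\le\ell^C\,\mathcal I . \tag{S2}
$$

Set $\theta_k=-s(kh)/\mathcal I$ if $|k|\le m$ and $kh$ is within $b/2$ of a heavy cell. Set $\theta_k=0$ otherwise. Then $\|\theta\|_\infty\le1/(b\mathcal I)\le\ell^C/\lambda$.

We have $6h\le b$. So if $\theta_k\bar B_k(z)\ne0$, then $z$ and $kh$ lie in a common interval $J$. By (S2), $\int M_\theta^2f\le\ell^C/\mathcal I\le\ell^C$.

Let $\mathcal G$ be the set of $z$ that lie in a heavy cell and satisfy $|z|\le\Lambda/(2\lambda)$. For $z\in\mathcal G$, every $k$ with $B_k(z)\neq0$ has $\theta_k=-s(kh)/\mathcal I$. Hence $|\mathcal I\psi_\theta(z)+s(z)|\le2h\sup_J|s'|$, and (S2) gives

$$
\int_{\mathcal G}(\mathcal I\psi_\theta+s)^2f\le\ell^C(h/b)^2\,\mathcal I\le\ell^C\mathcal I/\Lambda^2 .
$$

By Chebyshev's inequality and the definition of a heavy cell,

$$
\pi:=\int_{\mathcal G^c}f\le\frac{4\lambda^2(\sigma^2+v)}{\Lambda^2}+\frac{\Lambda n^{-10}}{\lambda\rho}\le\frac{\ell^C\lambda^2}{\Lambda^2}.
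$$

We have $|\mathcal I\psi_\theta|\le1/b$ everywhere. Also $s(z)=-\mathbb E[Z\mid\varepsilon_1+\sqrt vZ=z]/\sqrt v$. Splitting according to whether $Z^2\le20\ell$ gives $\int_{\mathcal G^c}s^2f\le(20\ell\pi+n^{-9})/v$. So $\mathcal G^c$ contributes at most $\ell^C/\Lambda^2$, and altogether

$$
\int(\mathcal I\psi_\theta+s)^2f\le\ell^C\,\mathcal I/\Lambda^2 .
$$

The bound on $\int\psi_\theta^2f$ follows from the triangle inequality. The bound on $\int\psi_\theta'f=-\int\psi_\theta sf$ follows from the Cauchy–Schwarz inequality. ∎

### A.3 Empirical process bounds

For $a\in\mathbb R^{T+2}$ let $z^a=\varepsilon+\Phi a$. Below, $\mathbb E$ refers to one entry of $z^a$, with $a$ and $\theta$ held fixed.

**Lemma S2.** With probability at least $1-n^{-2}$, we have $\max_{i,j}|\Phi_{ij}|\le\ell$ and $\|n^{-1}\Phi^\top\Phi-\mathrm{Id}\|\le\ell^2/\sqrt n$, and the following holds. Let $|a|\le2\lambda\ell$ and $\|\theta\|_\infty\le\Lambda/\lambda$. Suppose that $\|M_\theta(z^a)\|_n^2$ or $\mathbb EM_\theta^2$ is at most $4\Lambda^2$. Then

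$$
\langle H(z^a)\rangle-\mathbb EH=\tilde O(\omega)\quad\text{for }H\in\{M_\theta^2,\ \psi_\theta^2,\ \psi_\theta'\}, \tag{S3}
$$

$$
\big|n^{-1}\Phi^\top\psi_\theta(z^a)-a\,\langle\psi_\theta'(z^a)\rangle\big|\lesssim\lambda\omega . \tag{S4}
$$

*Proof.* The two bounds on $\Phi$ are standard Gaussian tail bounds. Put $\pi_k(a)=\mathbb E\bar B_k^2$, and consider the summands

$$
\Phi_{ij}B_k(z_i^a),\qquad hB_k'(z_i^a),\qquad B_k(z_i^a)B_l(z_i^a),\qquad\bar B_k(z_i^a)^2 .
$$

Multiply each by the indicator that row $i$ of $\Phi$ is bounded by $\ell$. This changes its mean by less than $n^{-10}$, and the truncated summand is at most $\ell\bar B_k(z_i^a)$ in absolute value.

Apply Bernstein's inequality with a union bound over $j,k,l$ and over an $n^{-10}$-net of values of $a$. There are $n^{O(T)}$ cases. With the required probability, each sample mean is within

$$
\ell^C\big(\sqrt{\pi_k(a)/n}+1/n\big)
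$$

of its expectation. The summands and $\pi_k$ are $n^2$-Lipschitz in $a$, so this extends from the net to all $a$.

Let $\mathsf M^2=\mathbb EM_\theta^2=\sum_k\theta_k^2\pi_k$. Since $m/n\lesssim1/p\le\lambda^2\omega^2$, the Cauchy–Schwarz inequality gives

$$
\sum_k|\theta_k|\Big(\sqrt{\frac{\pi_k}n}+\frac1n\Big)\le\sqrt{\frac{2m+1}n}\,\mathsf M+\frac{(2m+1)\Lambda}{\lambda n}\lesssim\lambda\omega(1+\mathsf M). \tag{S5}
$$

Expanding $M_\theta^2$ and using $\|\theta\|_\infty\lesssim1/\lambda$ shows that $\|M_\theta(z^a)\|_n^2-\mathsf M^2=\tilde O(\omega(1+\mathsf M))$. Under either hypothesis, therefore, $\mathsf M\le3\Lambda$, and (S5) is $\lesssim\lambda\omega$.

The expansions of $M_\theta^2$, $\psi_\theta^2$ and $\psi_\theta'$ each carry one further factor, $\|\theta\|_\infty$ or $1/h$. Both are $\lesssim1/\lambda$, which proves (S3).

In the same way, $n^{-1}\Phi^\top\psi_\theta(z^a)$ is within $\tilde O(\lambda\omega)$ of its mean. By Stein's lemma that mean is $a\,\mathbb E\psi_\theta'$. Now (S4) follows from (S3) and $|a|\lesssim\lambda$. ∎

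### A.4 Proof of Proposition 6

Work on the event of Lemma S2 and write $z=z^a$. For $\|\theta\|_\infty\le\Lambda/\lambda$, the Lipschitz constants in (S1) are $\lesssim\lambda^{-2}$. Hence

$$
\|M_\theta(e)-M_\theta(z)\|_n+\|\psi_\theta(e)-\psi_\theta(z)\|_n\lesssim\zeta . \tag{S6}
$$

For $j=0,1$, the mean value theorem and (S1) give

$$
|\psi_\theta^{(j)}(e_i)-\psi_\theta^{(j)}(z_i)|\le4h^{-j-1}|\Delta_i|\big\{M_\theta(e_i)+4\|\theta\|_\infty|\Delta_i|/h\big\}.
$$

If also $\|M_\theta(e)\|_n\le\Lambda$, averaging over $i$ yields

$$
\big\langle|\psi_\theta^{(j)}(e)-\psi_\theta^{(j)}(z)|\big\rangle\lesssim\lambda^{-j-1}(\lambda^2\zeta+\lambda^2\zeta^2)\lesssim\lambda^{1-j}\zeta . \tag{S7}
$$

*Feasibility and value of the program.* Apply (S3), (S6) and (S7) to $\theta^v$ from Lemma S1. All the resulting errors are at most $\Lambda^C\zeta\le1/\Lambda$. Thus

$$
\|M_{\theta^v}(e)\|_n\le\ell^C,\qquad|\langle\psi_{\theta^v}'(e)\rangle-1|\le\frac{\ell^C}\Lambda,\qquad\|\psi_{\theta^v}(e)\|_n^2\le\frac1{\mathcal I(v)}+\frac{\ell^C}\Lambda .
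$$

Since $\Lambda$ exceeds every power of $\ell$, the vector $\theta^v/\langle\psi_{\theta^v}'(e)\rangle$ is feasible in (4). So the minimizer $\hat\psi=\psi_{\hat\theta}$ exists and satisfies the basic inequality

$$
\|\hat\psi(e)\|_n^2\le1/\mathcal I(v)+\ell^C/\Lambda . \tag{S8}
$$

*Near-orthogonality.* By (S6), $\|M_{\hat\theta}(z)\|_n\le2\Lambda$, so (S4) applies to $\hat\theta$. Combine it with (S7), the bound $|\Phi_{ij}|\le\ell$ and the constraint $\langle\hat\psi'(e)\rangle=1$. This gives

$$
|n^{-1}\Phi^\top\hat\psi(e)-a|\lesssim\lambda\zeta . \tag{S9}
$$

Now $q=\Phi a+\Delta-\hat\psi(e)$. We have $|n^{-1}\Phi^\top\Phi a-a|\lesssim\lambda n^{-1/2}$ and $|n^{-1}\Phi^\top\Delta|\le2\|\Delta\|_n$. The first claim follows.

*Risk.* Expand the square and use (S9):

$$
\|q\|_n^2=\|\Phi a\|_n^2-2a^\top n^{-1}\Phi^\top\hat\psi(e)+\|\hat\psi(e)\|_n^2+\tilde O(\zeta)=\|\hat\psi(e)\|_n^2-v+\tilde O(\zeta).
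$$

In words, the minimized SURE equals the loss up to $\tilde O(\zeta)$. With (S8), this proves the second claim. ∎

### A.5 Proof of Lemma 7

The column space of $X$ is a uniformly distributed $p$-dimensional subspace, independent of $(\varepsilon,\xi)$. We condition on $(\varepsilon,\xi)$ and reveal $P$ two dimensions at a time. Unit vectors are normalized in $\|\cdot\|_n$.

Suppose that orthonormal vectors $u_s,w_s$, $s<t$, have been constructed. Let $K_t$ be their span, with $K_0=\{0\}$. The inductive hypothesis has three parts:

- $K_t$ is invariant under $P$ and contains $q_0,\dots,q_{t-1}$.
- The action of $P$ on $K_t$ has been revealed.
- Given all that has been revealed, $P$ restricted to $K_t^\perp$ is a uniformly distributed projection of rank $p-t$.

Then $q_t$ is determined by what has been revealed. Choose a unit vector $u_t\perp K_t$ with $q_t\in K_t+\mathbb Ru_t$. By rotation invariance,

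$$
Pu_t=b_tu_t+\sqrt{b_t(1-b_t)}\,w_t,
$$

where $b_t\sim\mathrm{Beta}\big(\frac{p-t}2,\frac{n-p-t}2\big)$ and $w_t$ is an independent uniform unit vector in $(K_t+\mathbb Ru_t)^\perp$. The identity $P^2=P$ gives

$$
Pw_t=\sqrt{b_t(1-b_t)}\,u_t+(1-b_t)w_t .
$$

So $K_{t+1}$ is invariant, and $P$ has rank one on the new plane. The conditional law of $P$ on $K_{t+1}^\perp$ is invariant under rotations of that space. This completes the induction.

To define $\phi_t$, multiply $w_t/\sqrt n$ by an independent $\chi_{n-2t-1}$ variable, and add an independent standard Gaussian vector in $K_t+\mathbb Ru_t$. Given the past, $\phi_t$ is standard Gaussian in $\mathbb R^n$. Hence $\Phi$ has the stated law.

By chi-square tail bounds, with probability at least $1-n^{-2}$ we have, for all $t\le T$,

$$
\|w_t-\phi_t\|_n\le\ell^Cn^{-1/2},\qquad|b_t-\kappa|\le\ell^C\sqrt{\kappa/n}.
$$

On this event, $W$ acts on the plane spanned by $(u_s,w_s)$ as the matrix

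$$
\begin{pmatrix}0&\lambda\\ \lambda&1-\lambda^2\end{pmatrix}+\tilde O(n^{-1/2}).
$$

Write $q_t=\sum_{s\le t}\alpha_su_s+\sum_{s<t}c_sw_s$, and put $c_t=0$. For $s<t$ we have $c_s=\langle q_t\phi_s\rangle+\tilde O(n^{-1/2})$. Thus $|c|\lesssim\lambda\zeta$, and $c=0$ when $t=0$. Therefore

$$
Wq_t=\sum_{s\le t}\{\lambda\alpha_s+(1-\lambda^2)c_s\}\phi_s+\Delta,\qquad\|\Delta\|_n\lesssim\lambda|c|+n^{-1/2}\lesssim\lambda^2\zeta .
$$

Let $a$ consist of $\rho$, followed by these coefficients, padded with zeros. Then $|a|\ge\rho$. The formula for $|a|^2$ follows from $|\alpha|^2=\|q_t\|_n^2-|c|^2$. Finally,

$$
\|Pq_t\|_n^2=\sum_s\big(\sqrt{b_s}\,\alpha_s+\sqrt{1-b_s}\,c_s\big)^2\le\kappa\|q_t\|_n^2+\tilde O(\lambda^2\zeta).\qquad∎
$$

### A.6 Putting everything together: proof of Theorem 1

Work on the events of Proposition 6 and Lemma 7, and on the event $\|\varepsilon\|_n\le\ell$. By Markov's inequality, the last event fails with probability at most $1/\ell$. Let $\zeta_t=\Lambda^{C_1t}\omega$ for a large absolute constant $C_1$. Since $T\log\Lambda=o(\ell)$, we have $\zeta_{T+1}\le n^{-\gamma/2}$.

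We show by induction that the hypotheses of Lemma 7 hold at step $t$ with $\zeta=\zeta_t$. They hold at $t=0$, because $q_0=-\varepsilon$. Suppose they hold at some $t<T$. Then Lemma 7 puts $e_{t+1}$ in the form required by Proposition 6, with an admissible variance

$$
v_{t+1}\le\lambda^2(\|q_t\|_n^2+2\ell^{-2}).
$$

Proposition 6 then gives $|n^{-1}\Phi^\top q_{t+1}|\le\lambda\zeta_{t+1}$ and

$$
\|q_{t+1}\|_n^2\le\mathcal R(v_{t+1})+\ell^{-2}\le\ell^2 .
$$

This completes the induction.

*From $q_T$ to $\hat\beta$.* By (6), $\hat\beta-\beta=-(X^\top X)^{-1}X^\top q_T$, and $q_T$ is a function of $(P,\varepsilon,\xi)$. Given $P$, the left singular vectors of $X\Sigma^{-1/2}$ form a uniformly distributed orthonormal basis of the column space, independent of the singular values. Hence, given $(P,\varepsilon,\xi)$, the loss is distributed as $|Pq_T|^2$ times a diagonal entry of an inverse Wishart matrix. That is,

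$$
\|\hat\beta-\beta\|_\Sigma^2\overset d=n\|Pq_T\|_n^2/\chi^2_{n-p+1}.
$$

With probability at least $1-n^{-2}$, the denominator is at least $n(1-\kappa)(1-\ell/\sqrt n)$. Define $v_{T+1}:=\|\hat\beta-\beta\|_\Sigma^2$. The last claim of Lemma 7 gives $v_{T+1}\le\lambda^2(\|q_T\|_n^2+2\ell^{-2})$. In summary,

$$
v_1\le2\lambda^2\ell^2,\qquad v_{t+1}\le\lambda^2\mathcal R(v_t)+3\lambda^2\ell^{-2}\quad(1\le t\le T). \tag{S10}
$$

*Solving the recursion.* Let $\delta=\ell^{-1/2}$, and define $\kappa'$ by $\kappa'/(1-\kappa')=(1+\delta)\lambda^2$. Then $\kappa'\le(1+\delta)\kappa$. Put $\bar v=v_*(\kappa')$.

For $v>\bar v$, the definition of $v_*$ gives $\lambda^2\mathcal R(v)<v/(1+\delta)$. By the monotonicity in (3), it follows that

$$
\lambda^2\mathcal R(v)\le\frac{\max\{v,\bar v\}}{1+\delta}\quad\text{for all }v>0 .
$$

So (S10) implies $(v_{t+1}-\bar v)_+\le(v_t-\bar v)_+/(1+\delta)+3\lambda^2\ell^{-2}$. Iterating,

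$$
(v_{T+1}-\bar v)_+\le2\lambda^2\ell^2e^{-\ell^{1/6}/2}+6\lambda^2\ell^{-3/2}\le\kappa/\ell .
$$

Since $v_*$ is nondecreasing, this is the claimed bound. The total failure probability is at most $1/\ell+3n^{-2}\le2/\ell$. ∎

### A.7 Proof of Corollary 2

For part 1, it suffices to show that $v_*$ is right-continuous. Let $\kappa_j\downarrow\kappa$ and $v_*(\kappa_j)\downarrow v$. If $v>0$, continuity of $\mathcal I$ gives $v\mathcal I(v)\le\kappa$, so $v\le v_*(\kappa)$. If $v=0$, the same inequality is trivial.

For part 2, recall that $v_*(\kappa)\le\lambda^2\sigma^2$. By (3), this gives $v_*(\kappa)\le\lambda^2\mathcal R(\lambda^2\sigma^2)$. Finally, $\mathcal R(v)\to1/\mathcal I(0)$ as $v\to0$. ∎

## B Proof of Theorem 3

Since $F$ is known, we may center it. Write $\mathsf h$ for differential entropy, and let $H(v)=\mathsf h(\varepsilon_1+\sqrt vZ)$. Our assumptions make $H(0)$ finite. De Bruijn's identity (Barron, 1986) states that

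$$
H(v)-H(0)=\tfrac12\int_0^v\mathcal I(u)\,du .
$$

For $a>1$, let $v(a)=v_*(1/a)$. This is the unique solution of $a\,v\,\mathcal I(v)=1$. It is continuous and strictly decreasing in $a$, and it tends to zero as $a\to\infty$.

Suppose that the theorem fails. Define $\tilde v(a)=v(a)$ for $a\le1/\kappa$, and $\tilde v(a)=\min\{v(a),v_1\}$ for $a>1/\kappa$. Then

$$
\eta:=\int_1^\infty\{H(v(a))-H(\tilde v(a))\}\,da>0 .
$$

Let $D_a$ denote the first $\lceil ap\rceil$ observations from model (1). Give $\beta$ the prior $\mathrm N(0,\tau_p^2\mathrm{Id})$, with $\tau_p$ to be chosen in Step 3. Put

$$
\mathsf h_a=p^{-1}\mathsf h(\beta\mid D_a)+\tfrac12\log p .
$$

**Step 1: estimators.** Fix $a>1$. By Corollary 2 and our supposition, there is an estimator $\tilde\beta$ based on $D_a$ whose loss $L$ satisfies $L\le\tilde v(a)+o_{\mathbb P}(1)$, uniformly in $\beta$.

The loss of least squares has bounded mean and converges in probability to $\sigma^2/(a-1)$. Replace $\tilde\beta$ by least squares whenever the two are farther apart than a large constant. Then add an independent $\mathrm N(0,p^{-2}\mathrm{Id})$ vector. These changes preserve $L\le\tilde v(a)+o_{\mathbb P}(1)$, and they ensure that $\mathbb EL=O(1)$ and $\mathbb E|\log L|=O(\log p)$.

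Fix $t>0$, and let $K=\lfloor t^{-1}\log L\rfloor$ and $w=e^{tK}$. Then $w\le L\le e^tw$. The Shannon entropy of $K$ is at most $C(1+\mathbb E|K|)=o(p)$.

**Step 2: upper bounds on entropy.** Let $a'>a$, and let $(X',y')$ be the $k$ observations in $D_{a'}$ that are not in $D_a$. Then

$$
\mathsf h(\beta\mid D_a)-\mathsf h(\beta\mid D_{a'})=\mathsf h(y'\mid D_a,X')-kH(0)\le\mathsf h(y'-X'\tilde\beta\mid K)-kH(0)+o(p).
$$

Given $L$, each entry of $y'-X'\tilde\beta$ has the law of $\varepsilon_1+\sqrt LZ$. We bound its entropy given $K$ by its cross-entropy with $f_w$. Since $(-\log f_w)''\le1/w$,

$$
\mathbb E\big[-\log f_w(\varepsilon_1+\sqrt LZ)\mid L\big]\le H(w)+\frac{L-w}{2w}\le H(L)+\frac{e^t-1}2 .
$$

The function $H$ grows logarithmically and $\mathbb EL=O(1)$. Hence $\limsup\mathbb EH(L)\le H(\tilde v(a))$. Letting $t\to0$ gives

$$
\limsup\,(\mathsf h_a-\mathsf h_{a'})\le(a'-a)\{H(\tilde v(a))-H(0)\}. \tag{S11}
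$$

Similarly, the Gaussian maximum entropy bound for $\beta-\tilde\beta$ given $K$ yields

$$
\limsup\,\mathsf h_a\le\tfrac12\log\{2\pi e\,v(a)\}. \tag{S12}
$$

Both bounds hold for every choice of $\tau_p$.

**Step 3: a lower bound on entropy.** Fix $a_0\in(1,1/\kappa)$, and let $(X,y)=D_{a_0}$ have $k$ rows. We have $\mathsf h(\beta\mid D_{a_0})=\mathsf h(\beta)+kH(0)-\mathsf h(y\mid X)$. Bounding the last entropy by that of a Gaussian vector with the same covariance gives

$$
\mathsf h(\beta\mid D_{a_0})\ge kH(0)-\frac{k-p}2\log(2\pi e\sigma^2)-\frac12\mathbb E\log\det\big(X^\top X+\sigma^2\tau_p^{-2}\mathrm{Id}\big).
$$

By Bartlett's decomposition and Jensen's inequality, $\mathbb E\log\det X^\top X\le\sum_{i<p}\log(k-i)$. Choosing $\tau_p$ large enough, we obtain

$$
\liminf\,\mathsf h_{a_0}\ge a_0H(0)-\frac{a_0-1}2\log(2\pi e\sigma^2)-\frac12\int_{a_0-1}^{a_0}\log u\,du=:H(0)+\frac12-r(a_0), \tag{S13}
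$$

where $r(a_0)\to0$ as $a_0\downarrow1$.

**Step 4: comparing areas.** Take $a_1$ so large that $v(a_1)<v_1$. Sum (S11) over finer and finer partitions of $[a_0,a_1]$, and combine the result with (S12) and (S13):

$$
H(0)+\frac12-r(a_0)-\frac12\log\{2\pi e\,v(a_1)\}\le\int_{a_0}^{a_1}\{H(v(a))-H(0)\}\,da-\eta .
$$

Along the curve $v(a)$ we have $a\,dH=\frac12a\mathcal I\,dv=dv/(2v)$. Integration by parts therefore shows that the integral equals

$$
\Big[a\{H(v(a))-H(0)\}-\tfrac12\log v(a)\Big]_{a_0}^{a_1}.
$$

At the lower endpoint, use $a_0>1$ and $H(v)\ge\max\{H(0),\frac12\log(2\pi ev)\}$. This leaves

$$
\frac12+\eta-r(a_0)\le a_1\{H(v(a_1))-H(0)\}\le\frac{\mathcal I(0)}{2\,\mathcal I(v(a_1))}.
$$

Letting $a_0\downarrow1$ and $a_1\to\infty$ gives $\eta\le0$, a contradiction. ∎

## C Proof of Theorem 4

Now $\omega=\sqrt n/p\to\infty$. Set

$$
\alpha=\omega^{1/4}\kappa\to0,\qquad\tau^2=\frac1{4\alpha},\qquad N=\lceil\sqrt n\rceil .
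$$

Draw $\mu_1,\dots,\mu_N$ independently from $\mathrm N(0,\tau^2)$, and let

$$
F=(1-\alpha)\,\mathrm N(0,1/2)+\frac\alpha N\sum_{j=1}^N\delta_{\mu_j}.
$$

With probability tending to one, $\int x^2\,dF\le1$.

**The benchmark is small.** Let $v_0=3\kappa$ and $t=5\sqrt{v_0}$. Let $S$ be the union of the intervals $[\mu_j-\sqrt{v_0},\mu_j+\sqrt{v_0}]$ over those $j$ with $|\mu_j|\ge\tau/2$. Since $\mathbb P(|Z|\le1)\,\mathbb P(|Z|\ge1/2)>0.42$, we have $\int_Sf_{v_0}\ge0.4\alpha$ with probability tending to one.

The mass of the shifted set $S+t$ has three sources.

- The Gaussian component contributes $e^{-c/\alpha}=o(\alpha)$, for some $c>0$.
- The atoms contribute at most $\alpha\,\mathbb P(Z\ge4)$ in total to their own shifted intervals.
- Their expected contribution to the other shifted intervals is at most $\alpha N\sqrt{v_0}/\tau=O(\alpha\omega^{-7/8})$.

So $\int_{S+t}f_{v_0}\le0.1\alpha$ with probability tending to one. On these events,

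$$
\frac{t^2\,\mathcal I(v_0)}4\ge\int\Big(\sqrt{f_{v_0}(z)}-\sqrt{f_{v_0}(z+t)}\Big)^2dz\ge\big(\sqrt{0.4\alpha}-\sqrt{0.1\alpha}\big)^2=0.1\alpha .
$$

That is, $\mathcal I(v_0)\ge0.016\,\alpha/v_0$. As $\mathcal I$ is nonincreasing, $v\mathcal I(v)>2\kappa$ whenever $400\,\omega^{-1/4}\kappa\le v\le v_0$. For $v\ge v_0$ and large $n$, we have $v\mathcal I(v)\ge v/(1+v)>2\kappa$. Hence

$$
v_*(2\kappa;F)\le400\,\omega^{-1/4}\kappa=o(\kappa). \tag{S14}
$$

**No estimator attains it.** Draw $\beta\sim\mathrm N(0,\mathrm{Id})$. Reveal to the estimator which mixture component produced each error, including the index of the atom, but not the values $\mu_j$. Given these labels and $X$, the pair $(\beta,y)$ is jointly Gaussian.

In each group of observations that share an atom, subtract the first observation from the others. The differences are noiseless linear constraints on $\beta$. Their number is at most the number of pairs sharing an atom, whose expectation is at most

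$$
n^2\alpha^2/N\le\omega^{-1/2}p=o(p).
$$

The remaining observations have independent Gaussian errors of variance at least $1/2$.

With probability tending to one, the posterior of $\beta$ is therefore Gaussian on an affine subspace of dimension $p-o(p)$, with precision at most $2\|X\|^2+1\le5n$. By Anderson's inequality, every estimator satisfies

$$
\mathbb P\Big(|\tilde\beta-\beta|^2<\frac p{6n}\Big)\le\mathbb P\Big(\chi^2_{p-o(p)}<\frac{5p}6\Big)+o(1)\to0 .
$$

This probability is averaged over $(\beta,F)$. The second moment bound and (S14) hold with probability tending to one. So there are deterministic $(\beta_n,F_n)$ that satisfy both and along which the probability tends to zero.

**Knowledge of $F_n$ suffices.** Since $n\alpha/p\to\infty$, more than $p$ of the errors are atoms of $F_n$ with probability tending to one. Suppose that some $\beta'\ne\beta_n$ also had $p+1$ residuals equal to atoms. Then the column space of those $p+1$ rows of $X$ would contain one of finitely many nonzero vectors that are independent of $X$. This has probability zero. Thus, with probability tending to one, $\beta_n$ is the only vector with more than $p$ residuals equal to atoms of $F_n$. ∎
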